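# Bulk universality for orthogonal and symplectic ensembles under purely local conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For unitary ensembles (β = 2), bulk universality is known to require no smoothness of the weight. We prove this for the other two classical classes, β = 1 and β = 4. For any compactly supported measure with a density near $x_0$ that is continuous and positive at $x_0$, all rescaled correlation functions at $x_0$ converge to those of the GOE or GSE bulk. We also treat varying weights with continuous potentials.

## 1. Results

Throughout, $\beta\in\{1,4\}$ and $\gamma=\sqrt\beta$. Given a measure $\mu$ on $\mathbb R$ and a function $V$ on its support, consider the eigenvalue law
$$
\frac1Z\,|\Delta_N|^\beta\prod_{j=1}^N e^{-\beta NV(x_j)}\,d\mu(x_j),\qquad \Delta_N=\prod_{i<j}(x_j-x_i). \tag{1}
$$
Let $R_{N,k}$ be its $k$-point correlation function relative to $\mu$. This is $N!/(N-k)!$ times the integral of the density over $N-k$ variables. Put $s(r)=\frac{\sin\pi r}{\pi r}$, $s_\varrho(r)=\varrho\, s(\gamma\varrho r)$, and
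$$
\mathcal K_\varrho(r)=\begin{pmatrix}-s_\varrho'(r)& s_\varrho(r)\\ -s_\varrho(r)&\int_0^r s_\varrho-\frac12\mathbf 1_{\beta=1}\operatorname{sgn}r\end{pmatrix}.
$$
This is the Pfaffian kernel of the $\mathrm{Sine}_\beta$ process of intensity $\varrho$.

Call a measure **flat at $x_0$** if, near $x_0$, it is absolutely continuous with density between two positive constants, and $x_0$ is a Lebesgue point of that density. A density that is continuous and positive at $x_0$ qualifies.

Write $h$ for the density of $\mu$. We say that **universality holds at $x_0$ with scale $\lambda_N$** if, for every $k$, locally uniformly on $\mathbb R^k$,
$$
\Big(\frac{h(x_0)}{\lambda_N}\Big)^kR_{N,k}\Big(x_0+\frac{t_1}{\lambda_N},\dots,x_0+\frac{t_k}{\lambda_N}\Big)\longrightarrow\operatorname{Pf}\big[\mathcal K_1(t_i-t_j)\big]_{i,j=1}^k .
$$
By the method of moments, the rescaled point process then converges in law to $\mathrm{Sine}_\beta$.

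**Theorem 1.** *Let $V=0$, and let $\mu$ be any finite compactly supported measure that is flat at $x_0$. Put $\lambda_N=h(x_0)R_{N,1}(x_0)$. Then $\lambda_N\asymp N$, and universality holds at $x_0$ with scale $\lambda_N$.*

Now let $\Sigma=\operatorname{supp}\mu$. Let $\sigma$ be the equilibrium measure, that is, the probability measure on $\Sigma$ minimising $\iint\log\frac1{|x-y|}\,d\sigma\, d\sigma+2\int V d\sigma$. Write $\rho$ for its density.

**Theorem 2.** *Assume one of the following.*

*(a) $\Sigma$ is a finite union of nondegenerate closed intervals, $\mu'>0$ a.e. on $\Sigma$, $\int(1+|x|)^{-A}d\mu<\infty$ for some $A$, and $V$ is continuous. If $\Sigma$ is unbounded, $\liminf_{|x|\to\infty}V(x)/\log|x|>1$.*

*(b) $V=0$, $\Sigma$ is compact and regular for the Dirichlet problem, and $\mu$ is regular in the sense of Stahl and Totik.*

*If $\mu$ and $\sigma$ are flat at $x_0$, then universality holds at $x_0$ with scale $N\rho(x_0)$.*

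Both theorems hold for all $N\to\infty$, even or odd. Theorem 2 assumes nothing about the number of cuts or the behaviour of $\rho$ at the edges.

### Previous results

For **β = 2**, Lubinsky [L1] proved universality for regular measures on $[-1,1]$ that are absolutely continuous near $x_0$, with density continuous and positive at $x_0$. Totik [T] treated general supports, and Levin and Lubinsky [LL] treated varying weights. Removing the global regularity assumption remained open even when $\mu$ is Lebesgue measure near $x_0$ [L3, §2], until Eichinger, Lukić and Simanek [ELS] solved the problem.

For **β = 1, 4** the known hypotheses are much stronger, a gap noted in [BEY1].

- Pfaffian methods cover polynomial and Laguerre-type potentials [DG, DGKV] and generic real-analytic potentials [S1].
- Methods for general β cover analytic or sufficiently smooth potentials [BEY1, S2, BFG, LSY]. Bourgade, Erdős and Yau [BEY2] reached $V\in C^4$, with one cut and square-root edges.
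- The recent loop-equation characterisation of $\mathrm{Sine}_\beta$ [BH] is applied there to analytic one-cut potentials.
- The variational method [LS, EHL] needs less smoothness, but it averages over $x_0$ on a macroscopic scale.

To my knowledge, universality at a given point was not known for β = 1, 4 even for a general positive continuous weight on $[-1,1]$.

Theorem 2 extends the results of [L1] and [LL] to β = 1, 4, and Theorem 1 removes the global regularity assumption. The β = 2 theorem of [ELS] is still more general in two respects: it needs only a Lebesgue point with positive density, and it allows unbounded support.

### Method

Akemann, Ebke and Parra [AEP] study planar symplectic ensembles by relating the skew product to an inner product through multiplication by $z$. In particular, they use that $\langle q,zq\rangle_s$ is a squared norm to prove uniqueness of skew-orthogonal polynomials.

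We apply real-line versions of this identity (Lemma 3) to the reproducing skew-kernel divided by $z-w$. The resulting estimate replaces the extremal property of Christoffel functions used for β = 2. We then identify limits by normal families and Paley–Wiener theory, in the spirit of [L2]. Theorem 1 also uses conditioning on distant particles, as in [BEY1], and an identity of Ameur [A].

## 2. Skew kernels and the energy identity

Let $n=\gamma N$, and let $\mathcal P$ be the real polynomials of degree $<n$. Let $\nu$ be a finite measure with infinite support and $\int|t|^{\gamma n}d\nu<\infty$. Consider the ensemble $Z^{-1}|\Delta_N|^\beta d\nu^N$.

For **β = 4**, define
$$
\omega(p,q)=\tfrac12\int(pq'-p'q)\,d\nu,\qquad \mathcal E(p)=\int p^2d\nu,
$$
$$
\kappa(x,y)=\frac{2N}{Z}(x-y)\int\prod_{j=1}^{N-1}(x-x_j)^2(y-x_j)^2\,\Delta_{N-1}^4\,d\nu^{N-1}. \tag{2}
$$

For **β = 1**, put $\varepsilon q(x)=\frac12\int\operatorname{sgn}(x-y)q(y)\,d\nu(y)$ and define
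$$
\omega(p,q)=\int p\,\varepsilon q\,d\nu,\qquad \mathcal E(p)=\int_{\mathbb R}(\varepsilon p)^2dx .
$$
Here $\mathcal E(p)$ is used only when $p$ has *mean zero*, meaning $\int p\,d\nu=0$. In that case $\varepsilon p\in L^1\cap L^\infty$. Also define
$$
\begin{aligned}
\kappa(x,y)&=\frac{2N(N-1)}{Z}(y-x)\int\prod_{j=1}^{N-2}(x-x_j)(y-x_j)\,|\Delta_{N-2}|\,d\nu^{N-2},\\
S(x,y)&=\frac NZ\int\prod_{j=1}^{N-1}\operatorname{sgn}(x-x_j)\,(y-x_j)\;|\Delta_{N-1}|\,d\nu^{N-1}.
\end{aligned} \tag{3}
$$
Summing the jumps of $\prod_j\operatorname{sgn}(x-x_j)$ shows that $S(\cdot,y)-\varepsilon\kappa(\cdot,y)$ is constant.

For every $p\in\mathcal P$,
$$
\omega(p,\kappa(\cdot,y))=p(y)\quad(\beta=4),\qquad \int p\,S(\cdot,y)\,d\nu=p(y)\quad(\beta=1). \tag{4}
$$
Indeed, after symmetrising in the $N$ integration variables, the left side is the expected value at $y$ of the Hermite (β = 4) or Lagrange (β = 1) interpolant of $p$ at the particles.

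Thus these are the usual reproducing skew-kernels. The classical Pfaffian formula ([TW]; for general measures, [R, §1]) gives the correlation functions relative to $\nu$ as $\operatorname{Pf}[K(x_i,x_j)]$. On an interval where $\nu$ has a positive density,
$$
K=\frac12\begin{pmatrix}\partial_x\partial_y\kappa&\partial_x\kappa\\ \partial_y\kappa&\kappa\end{pmatrix}\ \ (\beta=4),\qquad
K=\begin{pmatrix}-\kappa(x,y)&S(y,x)\\-S(x,y)&\int_y^xS(x,t)\,d\nu(t)-\frac12\operatorname{sgn}(x-y)\end{pmatrix}\ \ (\beta=1). \tag{5}
$$
For β = 1 and odd $N$, this follows from the even case by adjoining an atom at $+\infty$ to $\nu$ and its indicator function to $\mathcal P$, with polynomials set to zero there.

We will use **gauge changes** by smooth functions $f>0$. Replace $\kappa$, $S$, $\nu$ in (5) by $f(x)f(y)\kappa$, $f(y)S$, $f^{-\gamma}\nu$. Row and column operations show that the Pfaffian is multiplied by $\prod f(x_i)^\gamma$. So it gives the correlation functions relative to $f^{-\gamma}\nu$.

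**Lemma 3 (energy identity).** *Let $p$ be real of degree at most $n-2$, with mean zero if β = 1. For every real $w$,*
$$
\omega\big(p,(t-w)p\big)=\tfrac12\mathcal E(p).
$$

*Proof.* For β = 4 this is the product rule. For β = 1, let $d\lambda=p\,d\nu$. Antisymmetrising, the left side equals $-\frac14\iint|x-y|\,d\lambda\,d\lambda$. Insert $|x-y|=\int(\mathbf 1_{x\le v}-\mathbf 1_{y\le v})^2dv$ and use $\lambda(\mathbb R)=0$. The result is $\frac12\int\lambda((-\infty,v])^2dv=\frac12\mathcal E(p)$. ∎

## 3. Weighted polynomials at the microscopic scale

Consider a sequence of pairs of measures $(\sigma_n,\mu_n)$ on $\mathbb R$, with $n=\gamma N\to\infty$. Positive constants $c,C,\delta$ do not depend on $n$, and $n$ is always large. Put
$$
U_n(z)=\int\log\Big|1-\frac zt\Big|\,d\sigma_n(t),\qquad \tilde p=p\,e^{-U_n},\qquad \|p\|=\sup_{\mathbb C}|\tilde p| .
$$
We assume the following.

- **(H1)** $\sigma_n$ has mass $n$ and support in $[-Cn,Cn]$, and $\mu_n(\mathbb R)\le Cn$. The function $U_n$ is continuous, and $\sup_{|z-z'|\le1}|U_n(z)-U_n(z')|=o(n)$.
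- **(H2)** On $[-4\delta n,4\delta n]$ both measures have densities with values in $[1/C,C]$. These densities tend to $1$ in $L^1_{\rm loc}(\mathbb R)$.
- **(H3)** $\|p\|^2\le e^{o(n)}\int\tilde p^2d\mu_n$, uniformly for $p\in\mathcal P$.

By the maximum principle, $\|p\|$ is attained on $\operatorname{supp}\sigma_n$ when $\deg p\le n$. In particular, $\|zp\|\le Cn\|p\|$ for $p\in\mathcal P$.

We apply Section 2 with $\nu=e^{-\gamma U_n}\mu_n$. Set
$$
\tilde\kappa(x,y)=\kappa(x,y) e^{-U_n(x)-U_n(y)},\qquad \tilde S(x,y)=S(x,y)e^{-U_n(y)},
$$
$$
b_n(x)=\int\frac{x-t}{1+(x-t)^2}\,d\sigma_n(t),\qquad b_n=b_n(0).
$$

**Proposition 4.** *Assume (H1)–(H3).*

*(i) If β = 4, then $e^{-b_n(z+w)}\kappa(z,w)\to\int_0^{z-w}s$ locally uniformly on $\mathbb C^2$.*

*(ii) If β = 1, then $\tilde S(x,y)\to s(x-y)$ and $\tilde\kappa(x,y)\to s'(x-y)$ locally uniformly on $\mathbb R^2$.*

*In both cases the correlation functions relative to $\mu_n$ converge locally uniformly to $\operatorname{Pf}[\mathcal K_{1/\gamma}(x_i-x_j)]$.*

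The last assertion follows from (i) and (ii) by (5), a gauge change, (H2) and Lemma 5 below. We prove (i) and (ii) in Section 4, after five lemmas.

**Lemma 5.** *For real $|x|\le3\delta n$ and $|z|\le T$,*
$$
|U_n(x+z)-U_n(x)-b_n(x)\operatorname{Re}z|\le C_T .
$$
*Moreover, $U_n(z)-b_n\operatorname{Re}z\to\pi|\operatorname{Im}z|$ locally uniformly.*

*Proof.* The expression inside the absolute value is $\int k_z(t-x)\,d\sigma_n(t)$, where
$$
k_z(t)=\log|1-z/t|+\frac{t\operatorname{Re}z}{1+t^2}.
$$
The family $\{k_z:|z|\le T\}$ is compact in $L^1(\mathbb R)$ and uniformly $O(t^{-2})$ at infinity. Also $\int k_z\,dt=\pi|\operatorname{Im}z|$. The region $|t|>4\delta n$ contributes $O(1/n)$. Both claims now follow from (H2). ∎

Write $p_n\Rightarrow f$ if $p_n(z)e^{-b_nz}\to f(z)$ locally uniformly on $\mathbb C$. By Lemma 5, this implies $\tilde p_n\to f$ locally uniformly on $\mathbb R$.

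Let $p^*(x)=\max_{|z-x|\le1}|\tilde p(z)|$. For real $x$, Cauchy's estimate gives
$$
|pq'-p'q|(x)\,e^{-2U_n(x)}\le p^*(x)q^*(x)\cdot\begin{cases}C,&|x|\le3\delta n,\\ e^{o(n)},&\text{always.}\end{cases} \tag{6}
$$
For the first bound, multiply $p$ and $q$ by $e^{-b_n(x)(z-x)}$, which preserves their Wronskian at $x$, and use Lemma 5. The second bound uses (H1).

**Lemma 6 (compactness).** *Let $p_n$ be complex polynomials of degree $<n$, with $\|p_n\|\le e^{o(n)}$ and $|\tilde p_n|\le C$ on $[-\delta n,\delta n]$. Then $|\tilde p_n|\le C+o(1)$ on compact subsets of $\mathbb C$. Hence a subsequence satisfies $p_n\Rightarrow f$, with $|f(z)|\le Ce^{\pi|\operatorname{Im}z|}$.*

*Proof.* In each half-plane, $\log|\tilde p_n|$ is subharmonic and at most $o(n)$. Seen from a bounded set, $\mathbb R\setminus[-\delta n,\delta n]$ has harmonic measure $O(1/n)$. The two-constants theorem gives the first claim. Lemma 5 and Montel's theorem give the second. ∎

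**Lemma 7 (energy controls size).** *Let $p\in\mathcal P$, with mean zero if β = 1. Then, uniformly in $p$,*
$$
\|p\|\le e^{o(n)}\mathcal E(p)^{1/2},\qquad |\tilde p(z)|\le C\mathcal E(p)^{1/2}\quad\text{for }|\operatorname{Re}z|\le2\delta n,\ |\operatorname{Im}z|\le1 .
$$

*Proof.* For β = 4 the first bound is (H3). For β = 1, put $F(x)=p(x)e^{-U_n(x+i)}$. We have $|\partial_xU_n(x+i)|\le n$ and $\|zp\|\le Cn\|p\|$. So (H1) and Cauchy's estimate give
$$
|F(x)|+|F'(x)|\le e^{o(n)}\|p\|/(1+|x|).
$$
By (H3), (H1), integration by parts and Cauchy–Schwarz,
$$
\|p\|^2\le e^{o(n)}\int F\tilde p\,d\mu_n=-e^{o(n)}\int F'\,\varepsilon p\,dx\le e^{o(n)}\|p\|\,\mathcal E(p)^{1/2}.
$$

For the second bound, choose a smooth $\chi:\mathbb R\to[0,1]$ that equals $0$ on $[-2\delta,2\delta]$ and $1$ outside $[-3\delta,3\delta]$. Extend it to both half-planes by the Poisson integral. The functions $\chi_n(z)=n\chi(z/n)$ are nonnegative and uniformly Lipschitz.

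By the maximum principle, $|\tilde p|e^{-\chi_n}$ attains its maximum $M$ over $\mathbb C$ at a real point $x_*$. Since $\chi_n\le C$ on the rectangle in the statement, it suffices to show $M\le C\mathcal E(p)^{1/2}$.

If $|x_*|>3\delta n$, then $M\le e^{-n}\|p\|$, and the first bound applies.

Otherwise, maximality gives $|\tilde p(x_*+z)|\le C|\tilde p(x_*)|$ for $|z|\le1$. By Lemma 5, the entire function $H(z)=p(x_*+z)e^{-b_n(x_*)z}$ then satisfies $|H|\le C|H(0)|$ on the unit disc. Cauchy's estimate gives $H(t)/H(0)\ge\frac12$ for real $|t|\le c$. By Lemma 5 again, $\tilde p$ has constant sign and modulus at least $cM$ on $[x_*-c,x_*+c]$.

For β = 4, (H2) now gives $\mathcal E(p)\ge cM^2$. For β = 1, the derivative of $\varepsilon p$ has constant sign and modulus at least $cM$ on that interval, which gives the same bound. ∎

For $0<\theta<1$ define
$$
\phi_\theta(z)=\frac1{2\pi}\int_{-\pi\theta}^{\pi\theta}\cos^8\Big(\frac{\xi}{2\theta}\Big)e^{i\xi z}d\xi=c_\theta\,\frac{\sin\pi\theta z}{\prod_{k=-4}^4(\theta z-k)},\qquad c_\theta\neq0 .
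$$
Note that $\int\phi_\theta=1$. Fix $\theta_0\in(0,1)$ such that the density of $\sigma_n$ is at least $1-\theta_0$ on $[-\delta n,\delta n]$.

**Lemma 8 (test polynomials).** *Let $\theta_0<\theta<1$ and $a\in\mathbb R$. There are real polynomials $f_n$ of degree at most $n-2$ such that $f_n\Rightarrow\phi_\theta(\cdot-a)$ and, for $|y|\le1$,*
$$
|\tilde f_n(x+iy)|\le(1+|x|)^{-5}\cdot\begin{cases}C,&|x|\le2\delta n,\\ e^{-cn},&|x|\ge\delta n/2.\end{cases} \tag{7}
$$

*Proof.* We use the standard discretisation of a potential (cf. [ST, Ch. VI]), after removing a little mass. Put
$$
\tau_n=\sigma_n-(1-\theta)\mathbf 1_{[-\delta n,\delta n]}dt\ \ge 0,\qquad W_n(z)=\int_{-\delta n}^{\delta n}\log|1-z/t|\,dt .
$$
We have $W_n(x+i)\ge W_n(x)=nW_1(x/n)$. The function $W_1$ is even and vanishes at $0$, and $W_1'(x)=\log|\frac{\delta+x}{\delta-x}|>0$ for $x>0$. Thus $W_n\ge0$ on $\mathbb R$, and $W_n(x)\ge cn$ for $|x|\ge\delta n/2$. Also $W_n(i)\to\pi$.

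Since $U_n$ is continuous, $\tau_n$ has no atoms. Let $t_0=a$. For every other integer $k$ for which it is possible, choose $t_k$ with $\int_a^{t_k}d\tau_n=k$. There are at most $n-cn$ such points. By (H1) and (H2), $t_k\to a+k/\theta$ for fixed $k$, and $|t_k-a|\ge c|k|$ for all $k$.

Let $P_n$ be a real polynomial with exactly these zeros, normalised by $\log|P_n(i)|=U_n(i)-(1-\theta)W_n(i)$. Let $D$ be the distribution function of $\sum\delta_{t_k}-\tau_n$, so that $|D|\le1$. Then
$$
\log|P_n(x+i)|-U_n(x+i)+(1-\theta)W_n(x+i)=\int\log\Big|\frac{x+i-t}{i-t}\Big|\,dD(t).
$$
For $x\ne0$, the integrand vanishes at $\pm\infty$, has two critical points, and has modulus at most $\log(1+|x|)$. Its total variation is therefore at most $4\log(1+|x|)$. Integrating by parts, and using that the zeros are real, we get for $|y|\le1$
$$
|P_n(x+iy)|\le|P_n(x+i)|\le(1+|x|)^4\,e^{U_n(x+i)-(1-\theta)W_n(x)}. \tag{8}
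$$

To identify the limit, write
$$
P_n(z)e^{-b_nz}=A_ne^{d_nz}\Big[(z-a)\prod_{k\ne0}\Big(1-\frac{z-a}{t_k-a}\Big)e^{(z-a)/(t_k-a)}\Big],
$$
with $d_n$ real and, after a choice of sign, $A_n>0$. The bracket converges locally uniformly to $\sin(\pi\theta(z-a))/(\pi\theta)$. The modulus of this limit is bounded above and below on $\operatorname{Im}z=1$.

Taking $z=i$ shows that $A_n$ has a positive limit. Then (8) and Lemma 5 give $\limsup_n e^{d_nx}\le C(1+|x|)^4$ for every real $x$, with $C$ independent of $x$. Hence $d_n\to0$.

Take $f_n$ to be a suitable constant multiple of $P_n/\prod_{|k|\le4}(z-t_k)$. For bounded $x$, (7) follows from the convergence. For the remaining $x$, it follows from (8), Lemma 5 and (H1). ∎

**Lemma 9 (limit equation).** *Let $F$ be entire and real on $\mathbb R$, with $|F(z)|\le C(1+|z|)^2e^{\pi|\operatorname{Im}z|}$. Let $\alpha,w\in\mathbb R$. Suppose that $\int Ff\,dt=\alpha f(w)$ for all $f=\phi_\theta(\cdot-a)$ with $\theta_0<\theta<1$ and $a\in\mathbb R$. Then there are real polynomials $A,B$ with*
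$$
F(w+r)=\alpha s(r)+A(r)\cos\pi r+B(r)\sin\pi r .
$$

*Proof.* The function $G=F-\alpha s(\cdot-w)$ satisfies $G*\phi_\theta=0$. The transform $\hat\phi_\theta$ is smooth and nonzero on $(-\pi\theta,\pi\theta)$, so the distribution $\hat G$ vanishes there. Letting $\theta\to1$, it vanishes on $(-\pi,\pi)$. By the Paley–Wiener–Schwartz theorem, $\hat G$ is supported in $[-\pi,\pi]$. So it is supported in $\{\pm\pi\}$. ∎

## 4. Proof of Proposition 4

The polynomial $\kappa$ is antisymmetric. Hence, for real $w$,
$$
\ell_w(z)=e^{-U_n(w)}\,\frac{\kappa(z,w)}{z-w}
$$
is a real polynomial of degree at most $n-2$, and $\tilde\ell_w(t)=\tilde\ell_t(w)$ for real $t$.

### The case β = 4

By (4),
$$
\omega\big(p,(t-w)\ell_w\big)=\tilde p(w)\qquad(p\in\mathcal P). \tag{9}
$$
Taking $p=\ell_w$, Lemma 3 gives $\mathcal E(\ell_w)=2\tilde\ell_w(w)$. Lemma 7 then yields
$$
\mathcal E(\ell_w)\le C\quad(|w|\le\delta n),\qquad \mathcal E(\ell_w)\le e^{o(n)}\quad(w\in\mathbb R). \tag{10}
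$$

Let $w_n\to w$ be real. By Lemmas 6 and 7, $\ell_{w_n}\Rightarrow\ell$ along a subsequence, with $|\ell(z)|\le Ce^{\pi|\operatorname{Im}z|}$. Passing to the limit in the energy identity on bounded intervals gives
$$
\int_{\mathbb R}\ell^2dt\le2\ell(w). \tag{11}
$$

Put $k=(t-w)\ell$, and take $p=f_n\Rightarrow f$ from Lemma 8 in (9). By (6), (7) and Lemma 7, the integrand relative to $\mu_n$ is $O((1+|t|)^{-4})$ for $|t|\le\delta n$ and exponentially small elsewhere. Therefore
$$
f(w)=\tfrac12\int(fk'-f'k)\,dt=\int fk'\,dt .
$$
Lemma 9 gives $k'(w+r)=s(r)+A\cos\pi r+B\sin\pi r$. The polynomials $A,B$ are constants, because $k(w+r)/r\in L^2$. Since $k(w)=0$,
$$
\ell(w+r)=\int_0^1\Big[\Big(\log\frac1\xi+A\Big)\cos\pi\xi r+B\sin\pi\xi r\Big]d\xi .
$$
Thus $\ell(w)=1+A$, and Plancherel's theorem gives $\int\ell^2=2+2A+A^2+B^2$. Inequality (11) forces $A=B=0$.

This identifies every subsequential limit, and proves the convergence in (i) for $z\in\mathbb C$ and real $w$.

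To allow complex $w$, let $z$ range over a compact set. By (10) and Lemmas 6 and 7, $|\tilde\ell_w(z)|$ is at most $C$ for $|w|\le\delta n$, and at most $e^{o(n)}$ for all real $w$. Apply Lemma 6 to the polynomial $w\mapsto e^{-U_n(z)}\kappa(z,w)/(z-w)$. It shows that $e^{-b_n(z+w)}\kappa(z,w)$ is locally uniformly bounded on $\mathbb C^2$. Vitali's theorem gives (i). ∎

### The case β = 1

Here $\tilde S(\cdot,w)$ equals $\varepsilon[(t-w)\ell_w]$ plus a constant, and
$$
\int\tilde p\,\tilde S(\cdot,w)\,d\mu_n=\tilde p(w)\qquad(p\in\mathcal P). \tag{12}
$$
Lemma 3 requires mean zero, so we must keep track of the mean of $\ell_w$. Fix $T>0$ and put
$$
m_n(w)=\int\tilde\ell_w\,d\mu_n,\qquad c_n(w)=-\frac12-\frac{m_n(w)}{\pi^2},\qquad M_n=1+\max_{|w|\le T}|c_n(w)| .
$$

**Step 1: the energy bound.** Fix one sequence $\varphi_n\Rightarrow\varphi=\phi_\theta$ from Lemma 8. By (7), $\int\tilde\varphi_nd\mu_n\to1$, so we may normalise this integral to equal $1$.

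For $|w|\le T$, the polynomial $g_w=\ell_w-m_n(w)\varphi_n$ has mean zero. Lemma 3, (12) and the antisymmetry of $\omega$ give
$$
\tfrac12\mathcal E(g_w)=\tilde g_w(w)+m_n(w)\int(t-w)\,\tilde\varphi_n\,\varepsilon g_w\,d\mu_n .
$$
The first term is $O(\mathcal E(g_w)^{1/2})$ by Lemma 7. So is the integral. On $|t|\le\delta n$, use (7) and Cauchy–Schwarz. Elsewhere, use (7) and $|\varepsilon g_w|\le Cn\|g_w\|\le e^{o(n)}\mathcal E(g_w)^{1/2}$. Hence
$$
\mathcal E(g_w)^{1/2}\le CM_n. \tag{13}
$$

**Step 2: the kernel up to one parameter.** We claim that, uniformly for $|t|,|w|\le T$ and with $r=t-w$,
$$
\begin{aligned}
\tilde S(t,w)&=s(r)+c_n(w)\cos\pi r+o(M_n),\\
\tilde\ell_w(t)&=s'(r)/r-\pi^2c_n(w)s(r)+o(M_n).
\end{aligned} \tag{14}
$$

It suffices to check this along a further subsequence of any subsequence, with $w_n\to w$. By (13) and Lemmas 6 and 7, we may assume
$$
1/M_n\to\alpha,\qquad m_n(w_n)/M_n\to m,\qquad g_{w_n}/M_n\Rightarrow g .
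$$
Then $\ell_{w_n}/M_n\Rightarrow\ell=g+m\varphi$, and $|\ell(z)|\le Ce^{\pi|\operatorname{Im}z|}$.

The functions $\varepsilon g_{w_n}/M_n$ are bounded in $L^2$ and uniformly Lipschitz on $[-\delta n,\delta n]$. A subsequence converges locally uniformly to some $G\in L^2$ with $G'=g$. Since $G$ has exponential type, the Paley–Wiener theorem gives $g\in L^2$ and $G(\pm\infty)=0$. Thus
$$
\ell\in L^2,\qquad \lim_{X\to\infty}\int_{-X}^X\ell\,dt=m. \tag{15}
$$

Next, $(\tilde S(t,w_n)-\tilde S(0,w_n))/M_n$ converges locally uniformly to $\int_0^t(v-w)\ell(v)\,dv$. By (13), Lemma 7 and (7), it is $O(1+t^2)$ for $|t|\le\delta n$ and at most $e^{o(n)}$ in modulus everywhere. Taking $p=\varphi_n$ in (12) therefore shows that $\tilde S(0,w_n)/M_n$ converges.

So $\tilde S(\cdot,w_n)/M_n\to F$, where $F'=(t-w)\ell$. Taking $p=f_n$ in (12) gives $\int Ff=\alpha f(w)$, and Lemma 9 applies. The polynomials $A,B$ are constants because $\ell\in L^2$, and $B=0$ because $F'(w)=0$. Hence
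$$
F(w+r)=\alpha s(r)+A\cos\pi r,\qquad \ell(w+r)=\alpha s'(r)/r-\pi^2As(r).
$$

The function $s'(r)/r=-\frac{\pi^2}2\int_0^1(1-\xi^2)\cos(\pi\xi r)\,d\xi$ has integral $-\pi^2/2$. So (15) gives $m=-\pi^2(\alpha/2+A)$, that is, $A=\lim c_n(w_n)/M_n$. This proves (14).

**Step 3: the parameter does not depend on $w$.** The symmetry $\tilde\ell_w(t)=\tilde\ell_t(w)$ and (14) give $c_n(t)-c_n(w)=o(M_n)$ for $|t-w|\le\frac12$. Put $c_n=c_n(0)$. Chaining, $c_n(w)=c_n+o(M_n)$ on $[-T,T]$, and so $M_n\sim1+|c_n|$. Since $T$ was arbitrary, we have locally uniformly, with $r=x-y$,
$$
\begin{aligned}
\tilde S(x,y)&=s(r)+c_n\cos\pi r+o(1+|c_n|),\\
\tilde\kappa(x,y)&=s'(r)-\pi c_n\sin\pi r+o(1+|c_n|).
\end{aligned} \tag{16}
$$

**Step 4: the parameter tends to zero.** Pass to a subsequence with $1/(1+|c_n|)\to\alpha$ and $c_n/(1+|c_n|)\to A$. Put $F(r)=\alpha s(r)+A\cos\pi r$.

By (5), the variance of the number of particles in $[0,T]$ is
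$$
\int_0^T\tilde S(x,x)\,d\mu_n+\iint_{[0,T]^2}\Big[\tilde\kappa(x,y)\Big(\int_y^x\tilde S(x,t)\,d\mu_n(t)-\tfrac12\operatorname{sgn}(x-y)\Big)-\tilde S(x,y)\tilde S(y,x)\Big]d\mu_n\,d\mu_n .
$$
Divide by $(1+|c_n|)^2$ and use (16). Since a variance is nonnegative,
$$
0\le\alpha F(0)\,T+\iint_{[0,T]^2}\Gamma(x-y)\,dx\,dy,\qquad \Gamma(r)=F'(r)\Big(\int_0^rF-\frac\alpha2\operatorname{sgn}r\Big)-F(r)^2 .
$$
As $|r|\to\infty$,
$$
\Gamma(r)=-A^2\sin^2\pi r-A^2\cos^2\pi r+o(1)\to-A^2 .
$$
Dividing the inequality by $T^2$ and letting $T\to\infty$ gives $A=0$. Thus $c_n\to0$, and (16) proves (ii). ∎

## 5. Proof of Theorem 2

Let $u(z)=\int\log|z-t|\,d\sigma(t)$. We use the following standard facts [ST, Theorems I.1.3, I.4.8, I.5.1]. The support of $\sigma$ is compact. The potential $u$ is continuous, hence uniformly continuous on $\mathbb C$. After adding a constant to $V$, we have $u\le V$ on $\Sigma$, with equality on $\operatorname{supp}\sigma$.

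Under the map $x\mapsto n\rho(x_0)(x-x_0)$, let
$$
\sigma_n=\text{image of } n\sigma,\qquad \mu_n=\text{image of }\ \frac{n\rho(x_0)}{h(x_0)}\,e^{-\gamma n(V-u)}\mu . \tag{17}
$$
Since $\gamma n=\beta N$, the ensemble (1) becomes the ensemble of Section 3.

Hypothesis (H1) follows from the facts above and the growth assumption on $V$. Hypothesis (H2) follows from flatness, since $V=u$ near $x_0$. As $V\ge u$ and $\gamma\le2$, (H3) follows from
$$
\sup_{\operatorname{supp}\sigma}|p|e^{-nV}\le e^{o(n)}\,\|pe^{-nV}\|_{L^2(\mu)},\qquad\deg p<n. \tag{18}
$$

In case (b), (18) is a standard characterisation of regularity [StT, Theorem 3.2.3].

In case (a), fix a small $\eta>0$. Cover $\operatorname{supp}\sigma$ by finitely many compact intervals $I\subset\Sigma$ on which $V$ oscillates by at most $\eta$. On each $I$, we have $\mu'\ge c_\eta>0$ outside a set of relative measure $\eta$. By Chebyshev's inequality, $|p|e^{-nV}\le C_\eta\|pe^{-nV}\|_{L^2(\mu)}$ outside a set of relative measure $2\eta$. The Remez inequality extends this bound to all of $I$ at the cost of a factor $e^{Cn\sqrt\eta}$. Since $\eta$ is arbitrary, (18) follows.

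Proposition 4 and a dilation by $\gamma$ complete the proof. ∎

## 6. Proof of Theorem 1

Normalise so that $x_0=0$ and $h(0)=1$, with $d\mu=h\,dx$ and $1/C\le h\le C$ on $J=[-1,1]$. Let $\operatorname{supp}\mu\subset[-d,d]$. Markov's inequality for polynomials implies the Nikolskii bound
$$
\max_I|p|^m\le\frac{CN^2}{|I|}\int_I|p|^m\,dx\qquad(\deg p\le2N,\ \ m=1,2,4) \tag{19}
$$
on any interval $I$.

We will condition on the particles outside $J$. This gives a mixture of sine processes with random intensity, and we then show that the intensity is asymptotically deterministic.

**Step 1: every subinterval of $J$ contains many particles.** Let $l_j(x)=\prod_{i\ne j}\frac{x-x_i}{x_j-x_i}$ be the Lagrange polynomials of the configuration. Multiplying $|\Delta_N|$ by $|l_j(x)|$ replaces $x_j$ by $x$. Hence, as in [A],
$$
\mathbb E\int|l_j|^\beta d\mu\le\mu(\mathbb R).
$$
By (19), the event
$$
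\mathcal G=\Big\{\max_j\max_J|l_j|\le e^{\sqrt N}\Big\}
$$
has probability at least $1-CN^3e^{-\sqrt N}$.

On $\mathcal G$, each fixed interval $I=[v-r,v+r]\subset J$ contains at least $c_IN$ particles for large $N$, where $c_I>0$. To see this, suppose that $I$ contains $k\le N/4$ particles, and put
$$
Q(x)=\Big(1-\frac{(x-v)^2}{4d^2}\Big)^{\lfloor N/4\rfloor}\prod_{x_j\in I}(x-x_j).
$$
Since $\deg Q<N$, interpolation gives $\max_J|Q|\le Ne^{\sqrt N}\max_j|Q(x_j)|$. A monic polynomial of degree $k$ reaches modulus $(r/4)^k$ on the middle half of $I$. Therefore
$$
\Big(\frac r4\Big)^k\Big(1-\frac{r^2}{16d^2}\Big)^{\lfloor N/4\rfloor}\le Ne^{\sqrt N}(2d)^k\Big(1-\frac{r^2}{4d^2}\Big)^{\lfloor N/4\rfloor},
$$
which forces $k\ge c_IN$.

**Step 2: the conditional equilibrium measure.** Let $Y$ be the set of particles outside $J$, and let $N'=N-|Y|$. Put $q(x)=\prod_{y\in Y}|x-y|$, which is a polynomial on $J$. Given $Y$, the particles in $J$ form the ensemble (1) with $N'$ particles, measure $\mu|_J$ and potential $V_Y=-\frac1{N'}\log q$.

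For $N'\ge1$, this potential is convex, so its equilibrium measure is supported on an interval $[a,b]$ [ST, Theorem IV.1.10]. Denote the density and logarithmic potential of that measure by $\rho_Y$ and $u_Y$. For a suitable constant,
$$
\Phi=N'u_Y+\log q-\text{const}
$$
vanishes on $[a,b]$ and is nonpositive on $J$.

Call $Y$ *good* if $N'\ge c_JN$ and $[a,b]\supset[-\frac12,\frac12]$. We claim that $Y$ is good on $\mathcal G$, for large $N$.

Suppose that $b<\frac12$. Up to a constant, $\Phi$ is the potential of a measure of mass $N$ in $[-d,d]$. So $\Phi''\le-N/(4d^2)$ on $(b,1)$. Together with $\Phi(b)=0$ and $\Phi\le0$, this gives $\Phi\le-cN$ on $[\frac34,1]$.

By Step 1, some particle $x_j$ lies in $[\frac34,1]$. On $J$ we have $l_j=qp$ with $\deg p<N'$, and $|p|e^{-N'u_Y}$ attains its maximum on $[a,b]$. Thus
$$
1=|l_j(x_j)|\le e^{\Phi(x_j)}\max_{[a,b]}|l_j|\le e^{-cN+\sqrt N},
$$
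a contradiction. In the same way, $a\le-\frac12$. This proves the claim.

Now sweep the point masses of $Y$ onto $[a,b]$ and add $N'$ times the equilibrium measure. The resulting measure has mass $N$ and constant potential on $[a,b]$, so it is $N$ times the arcsine law. The formula for the balayage of a point mass [ST, §II.4] gives
$$
N'\rho_Y(x)=\frac{B(x)}{\pi\sqrt{(x-a)(b-x)}},\qquad B(x)=N-\sum_{y\in Y}\frac{\sqrt{(y-a)(y-b)}}{|x-y|}.
$$
On $[a,b]$ the function $B$ is concave, satisfies $0\le B\le N$, and has arcsine mean $N'$. For good $Y$, it follows that $B\ge N'/8$ and $|B'|\le4N$ on $[-\frac14,\frac14]$.

Consequently, uniformly over good $Y$:

- $\rho_Y$ is Lipschitz and lies between positive constants on $[-\frac14,\frac14]$.
- $\rho_Y$ is bounded in $L^{3/2}$, so the potentials $u_Y$ have a common modulus of continuity on $\mathbb C$.

Apply the rescaling (17) to the conditional ensembles along any sequence of good $Y$, with $n=\gamma N'$. These two properties and the flatness of $\mu$ give (H1) and (H2). Applying (19) on short subintervals of $[a,b]$, where $u_Y$ oscillates little, gives (H3).

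So Proposition 4 holds uniformly over good $Y$. Define $\varrho=N'\rho_Y(0)/N$ for good $Y$, and $\varrho=1$ otherwise. This random variable takes values in a fixed interval $[c,C]$.

**Step 3: averaging the kernel.** Dilate the line by $N$, and let $\nu$ be the image of $N\mu$. Let $\kappa,S,K$ be the kernels of the full ensemble for this $\nu$, and let $R_k$ be its correlation functions relative to $\nu$.

Let $\kappa_Y,S_Y,K_Y$ be the kernels of the conditional ensemble, whose measure is $q^\beta\nu|_{[-N,N]}$, after the gauge change $f=q^\gamma$. We set $\kappa_Y$ or $S_Y$ to zero when there are too few particles to define it. Then $R_{k,Y}=\operatorname{Pf}K_Y$ are the conditional correlation functions relative to $\nu$, and $R_k=\mathbb ER_{k,Y}$.

Split the integrals (2) and (3) according to which variables lie outside $[-N,N]$. If $x,y$ are inside and $x_j$ is outside, then $x-x_j$ and $y-x_j$ have the same sign. The outside variables therefore produce exactly the gauge factors. This gives $\kappa=\mathbb E\kappa_Y$ and $S=\mathbb ES_Y$ on $[-N,N]^2$. By (5),
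$$
K=\mathbb E\,K_Y .
$$

For good $Y$, Proposition 4 gives $K_Y(x,y)=\mathcal K_\varrho(x-y)+o(1)$, uniformly in $Y$ and locally uniformly in $x,y$. When β = 4, this also uses convergence of the derivative of the gauge factor. Near $0$, $q^2$ is a constant multiple of $e^{-U_n}$, and $(\log q)''=O(1/N)$ in microscopic coordinates. So the convergence $U_n(t)-b_nt\to0$ of Lemma 5 holds in $C^1$ on bounded real intervals, as required.

For arbitrary $Y$, applying (19) in each variable gives $R_{k,Y}\le N^{C_k}$ on $[-N,N]^k$. From (2) and (3),
$$
|S_Y(x,y)|\le R_{1,Y}(y),\qquad |\kappa_Y(x,y)|\le2R_{2,Y}(x,y)\qquad(\beta=1),
$$
$$
|\kappa_Y(x,y)|\le2|x-y|\sqrt{R_{1,Y}(x)R_{1,Y}(y)}\qquad(\beta=4).
$$
Markov's inequality bounds the derivatives of the polynomial $\kappa_Y$. Thus the entries of $K_Y$ are at most $N^C$.

Since $Y$ is good except with probability $O(N^3e^{-\sqrt N})$, the other $Y$ contribute $o(1)$. Hence, locally uniformly,
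$$
R_k(x_1,\dots,x_k)=\mathbb E\operatorname{Pf}[\mathcal K_\varrho(x_i-x_j)]+o(1),\qquad K(x,y)=\mathbb E\,\mathcal K_\varrho(x-y)+o(1). \tag{20}
$$

**Step 4: the intensity is deterministic.** Let $\varrho_*$ be a subsequential limit in law of $\varrho$. Since $R_2=\operatorname{Pf}K$, the two statements in (20) give
$$
\mathbb E\operatorname{Pf}\big[\mathcal K_{\varrho_*}(x_i-x_j)\big]_{i,j=1}^2=\operatorname{Pf}\big[\mathbb E\,\mathcal K_{\varrho_*}(x_i-x_j)\big]_{i,j=1}^2 .
$$
Let $r=x_1-x_2\to\infty$. Then $s_{\varrho_*}(r)$ and $s'_{\varrho_*}(r)$ tend to zero uniformly, while the remaining entry stays bounded. The identity becomes $\mathbb E\varrho_*^2=(\mathbb E\varrho_*)^2$.

Hence $\operatorname{Var}\varrho\to0$. By (20), $\lambda_N/N=R_1(0)=\mathbb E\varrho+o(1)$. So $\lambda_N\asymp N$, and $\varrho-\lambda_N/N\to0$ in probability. The first statement in (20) now reads
$$
R_k(x_1,\dots,x_k)=\operatorname{Pf}\big[\mathcal K_{\lambda_N/N}(x_i-x_j)\big]+o(1).
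$$
Rescaling by $\lambda_N/N$ proves Theorem 1. ∎
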